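\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\br}{br}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IZ}{\mathbb{Z}}
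\let\wt=\widetilde
\let\wh=\widehat

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[A $Z^*$-theorem for blocks]{Endo-permutation sources and a $Z^*$-theorem for blocks of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the block-theoretic analogue of the $Z^*$-theorem for all primes $p\geq 5$: if a $p$-subgroup $Q$ is central in the fusion system of a $p$-block of a finite group $G$, then this block is Morita equivalent to the corresponding block of $C_G(Q)$, through a bimodule with endo-permutation source. The proof rests on a Jordan decomposition for blocks of arbitrary finite groups, which holds for every prime.
\end{abstract}

\maketitle

\section{Introduction}

Endo-trivial modules, and more generally endo-permutation modules, owe much of their importance to block theory. They are the sources of the bimodules in the Morita equivalences of Dade, Puig and K\"ulshammer--Puig. A Morita equivalence with such a source is called \emph{basic}, and it preserves the whole local structure of a block \cite{Pui99}. It is much harder to go the other way and to predict a basic Morita equivalence from the local structure.

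For principal blocks the model for such a prediction is the $Z^*$-theorem, due to Glauberman \cite{Gla66} for $p=2$ and a consequence of the classification of finite simple groups for odd $p$. It says that if a $p$-subgroup $Q$ is central in the fusion system of $G$, then $G=O_{p'}(G)C_G(Q)$, so that $G$ and $C_G(Q)$ have isomorphic principal blocks. One sees it at work in the determination by Koshitani and Lassueur \cite{KoLa20} of the endo-trivial modules of groups with semi-dihedral Sylow $2$-subgroups. They first replace $G$ by a central extension of $G/O_{2'}(G)$ and then run through a classification. An involution which is central in the fusion system becomes central in the group, and those cases are settled at once.

Now let $b$ be an arbitrary block of $G$, and let $(Q,e_Q)$ be a Brauer pair such that $Q$ is central in the fusion system of $b$. There is in general no factorisation of $G$, since $G$ may be simple. The \emph{$Z^*$-problem for blocks} asks whether $b$ and $e_Q$ are nevertheless Morita equivalent. It has its origin in work of Robinson \cite{Rob90}, Watanabe \cite{Wat91} and K\"ulshammer--Okuyama--Watanabe \cite{KOW00}, and it is stated in terms of Morita equivalences by Biland \cite{Bil}. For abelian defect groups Watanabe proved that the two blocks have the same numbers of ordinary and of modular irreducible characters. Biland constructed a stable equivalence, assuming a strong form of control of fusion and that the defect group is abelian or, for odd $p$, has a non-cyclic centre. We are not aware of a solution for any prime.

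The purpose of this article is to solve the problem for $p\geq 5$. Our strategy is a version for blocks of the two steps of \cite{KoLa20}, and it has three ingredients.
\begin{enumerate}
\item[1.] The first is the work of Bonnaf\'e--Rouquier \cite{BR03} and Bonnaf\'e--Dat--Rouquier \cite{BDR17}. We extend their equivalences, up to a twist of order prime to $p$, from a finite reductive group to any finite group in which it is a component. Ruhstorfer \cite{Ruh22} obtained such extensions for particular groups of automorphisms, and we borrow from him and from Digne \cite{Dig99} the use of restriction of scalars.
\item[2.] The second is Dade's theory of block extensions \cite{Dad73}. It measures how much of the fusion in a block of a component is lost in a covering block.
\item[3.] The third is Lusztig's theory of families \cite{Lus84}. It shows, without any case distinction, that an isolated block of a group of Lie type never loses enough fusion to acquire a centre.
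\end{enumerate}

We call $Q$ \emph{hypercentral} in a fusion system $\cF$ if $Q$ is normal in $\cF$ and $\Aut_\cF(Q)$ is a $p$-group. Our main result is the following.

\begin{thm}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p\geq5$. Let $b$ be a block of a finite group $G$, with maximal Brauer pair $(D,e_D)$ and fusion system $\cF$, and let $(Q,e_Q)\leq(D,e_D)$.
\begin{enumerate}
\item[\rm(a)] If $Q\leq Z(\cF)$, then $kGb$ is basic Morita equivalent to $kC_G(Q)e_Q$.
\item[\rm(b)] More generally, if $Q$ is hypercentral in $\cF$, then $kGb$ is basic Morita equivalent to $k[DC_G(Q)]e_Q$.
\end{enumerate}
\end{thm}

\noindent For $Q=D$ this is the structure theorem for nilpotent blocks. Our proof uses that theorem, the $Z^*$-theorem and the classification of finite simple groups. Since basic Morita equivalences lift to characteristic zero, we obtain:

\begin{cor}\label{cor:main}
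In the situation of Theorem~\ref{thm:main}(a), let $\cO$ be a sufficiently large complete discrete valuation ring of characteristic zero with residue field $k$. Then the blocks of $\cO G$ and $\cO C_G(Q)$ lifting $b$ and $e_Q$ are Morita equivalent. In particular they have the same decomposition matrix, the same Cartan matrix and the same number of irreducible characters of each height, and $Q$ embeds in the group of central units of the block of $\cO G$.
\end{cor}

Theorem~\ref{thm:main} follows from a structure theorem, of which the first two parts hold for every prime.

\begin{thm}\label{thm:red}
Let $p$ be any prime. Every $p$-block of a finite group is basic Morita equivalent to a block $b$ of a finite group $G$ with the following properties.
\begin{enumerate}
\item[\rm(a)] The block $b$ covers a unique block of each normal subgroup, $O_{p'}(G)\leq Z(G)$, and for no component $S$ of $G$ is the block $b_S$ of $S$ under $b$ nilpotent.
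\item[\rm(b)] If a component $S$ is a quotient of $\bG^F$, where $\bG$ is a simple simply connected algebraic group in characteristic different from $p$, then $b_S$ is isolated.
\item[\rm(c)] If $p\geq5$, then every hypercentral subgroup of the fusion system of $b$ is normal in $G$.
\end{enumerate}
\end{thm}

\noindent We do not prove part (c), and hence Theorem~\ref{thm:main}, for $p=2$ and $p=3$. Remark~\ref{rem:small} explains what is missing.

The article is organised as follows. Section~2 fixes the notation and Section~3 collects the results which we quote. In Section~4 we construct the equivalences needed for Theorem~\ref{thm:red}. In Section~5 we study isolated blocks of groups of Lie type, and in Section~6 we prove Theorems~\ref{thm:main} and~\ref{thm:red}.

\section{Notation and definitions}

Throughout, $k$ is an algebraically closed field of prime characteristic $p$, $G$ is a finite group, and modules are finitely generated. A \emph{block} of $G$ is a primitive idempotent of $Z(kG)$, and $\br_R$ is the Brauer homomorphism. Given a maximal $b$-Brauer pair $(D,e_D)$ and $R\leq D$, we let $e_R$ be the block of $C_G(R)$ with $(R,e_R)\leq(D,e_D)$. A subgroup $Q\leq D$ is \emph{normal} in the fusion system $\cF$ if every morphism $R\to R'$ of $\cF$ extends to a morphism $RQ\to R'Q$ which maps $Q$ onto itself. If $Q$ is hypercentral, then $N_G(Q,e_Q)=DC_G(Q)$ by the Sylow axiom.

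We write $E(G)$ for the product of the components of $G$, and $\mu(G)$ for the product of the orders of the non-abelian composition factors of $G$. Note that $\mu(H)\leq\mu(G)$ for $H\leq G$. Simple groups are named as in \cite{ATLAS}.

A module $V$ over a $p$-group is \emph{endo-permutation} if $V\otimes V^*$ is a permutation module. We say that a $kG$-module \emph{has endo-permutation sources} if each of its indecomposable summands has an endo-permutation source. This property is preserved by direct summands, induction and restriction, and a module has it if and only if its inflations do. It holds for $M$ whenever $M\otimes M^*$ is a $p$-permutation module. Two blocks are \emph{basic Morita equivalent} if some bimodule with endo-permutation source induces a Morita equivalence between them. This is an equivalence relation.

Let $\bH$ be a connected reductive group over $\overline{\IF}_r$, where $r\neq p$, with a Steinberg endomorphism $F$ and dual group $\bH^*$. For a semisimple $p'$-element $s\in\bH^{*F}$ we let $e_s^{\bH}$ be the central idempotent of $k\bH^F$ attached to $s$ in \cite{BM89}. A block $b$ with $be_s^{\bH}=b$ is said to lie \emph{in the series $s$}. It then contains a character of the Lusztig series $\cE(\bH^F,s)$ \cite[Theorem~9.12]{CE04}. We call $b$, and any block of a central quotient which it dominates, \emph{isolated} if $C^\circ_{\bH^*}(s)$ lies in no proper Levi subgroup of $\bH^*$. A pair $(\bT,\theta)$, with $\bT$ an $F$-stable maximal torus and $\theta\in\Irr(\bT^F)$, lies in the series $s$ if it is dual to a pair $(\bT^*,s)$. In this case $\Phi_\theta$ denotes the set of roots of $\bH$ with respect to $\bT$ which correspond to the roots of $C^\circ_{\bH^*}(s)$.

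\section{Known results}

We begin with the properties of basic Morita equivalences which allow us to change the group.

\begin{thm}\label{thm:basic}
Let $b$ and $b'$ be basic Morita equivalent blocks of $G$ and $G'$.
\begin{enumerate}
\item[\rm(a)] \cite[\S7.6]{Pui99} There is an isomorphism $D\to D'$ of defect groups which identifies the fusion systems.
\item[\rm(b)] \cite{PZ07} It can be chosen so that, if $Q\leq D$ is hypercentral with image $Q'$, then $k[DC_G(Q)]e_Q$ and $k[D'C_{G'}(Q')]e_{Q'}$ are basic Morita equivalent.
\item[\rm(c)] \cite[Theorem~1.13]{KL18} The equivalence lifts to a Morita equivalence over $\cO$.
\end{enumerate}
\end{thm}

\noindent The main theorem of \cite{PZ07} concerns stabilisers of local points. It gives (b) because $k[DC_G(Q)]e_Q$ has a simple module with vertex $D$, whose restriction to $C_G(Q)$ determines a $D$-stable local point of $Q$.

\begin{thm}\label{thm:clifford}
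Let $N\unlhd G$ and let $b$ be a block of $G$ with defect group $D$ covering a block $c$ of $N$.
\begin{enumerate}
\item[\rm(a)] {\rm(Fong--Reynolds)} The block $b$ is basic Morita equivalent to a block of the stabiliser of $c$.
\item[\rm(b)] \cite{KP90} If $c$ is $G$-stable and nilpotent, then $b$ is basic Morita equivalent to a block of a central $p'$-extension of a group $L$ with $D\cap N\unlhd L$ and $L/(D\cap N)\cong G/N$.
\item[\rm(c)] \cite[Theorem~3.4]{Mar96} Assume that $c$ is $G$-stable, that $G=NH$, and that $c'$ is an $H$-stable block of $L:=N\cap H$. If a bimodule inducing a Morita equivalence between $kNc$ and $kLc'$ extends to $(N\times L)\Delta H$, then inducing this extension to $G\times H$ gives a Morita equivalence between $kGc$ and $kHc'$.
\end{enumerate}
\end{thm}

\begin{thm}[$Z^*$-theorem; {\cite{Gla66}, \cite[Remark~7.8.3]{GLS98}}]\label{thm:Zstar}
If an element $z$ of order $p$ of a Sylow $p$-subgroup $P$ of $G$ is $G$-conjugate to no other element of $P$, then $z$ is central modulo $O_{p'}(G)$.
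\end{thm}

Next, let $\bL$ be an $F$-stable Levi subgroup of a connected reductive group $\bH$, and let $s\in\bL^{*F}$ be a semisimple $p'$-element with $C^\circ_{\bH^*}(s)\leq\bL^*$. For a parabolic subgroup $\bP$ with Levi complement $\bL$, let $\bY_\bP$ be the Deligne--Lusztig variety, and let $C_\bP:=\mathrm{G}\Gamma_c(\bY_\bP,k)e_s^{\bL}$ be Rickard's complex of $p$-permutation $(k\bH^F,k\bL^F)$-bimodules. An \emph{admissible} automorphism is an automorphism of the algebraic group $\bH$ which commutes with $F$ and stabilises $\bL$ and $e_s^{\bL}$.

\begin{thm}[\cite{BR03,BDR17}]\label{thm:BDR}\
\begin{enumerate}
\item[\rm(a)] The cohomology $M_\bP$ of $C_\bP$ is concentrated in degree $\dim\bY_\bP$. If $C_{\bH^*}(s)\leq\bL^*$, then $M_\bP$ induces a Morita equivalence between $k\bH^Fe_s^{\bH}$ and $k\bL^Fe_s^{\bL}$.
\item[\rm(b)] For a second parabolic subgroup $\bP'$ with Levi complement $\bL$ there is a bimodule isomorphism $\psi:M_{\bP'}\to M_\bP$. It commutes with all admissible automorphisms which stabilise both $\bP$ and $\bP'$.
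\item[\rm(c)] Let a finite $p$-group $P$ act by admissible automorphisms stabilising $\bP$, and let $R$ be a $p$-subgroup of $(\bH^F\times\bL^F)\rtimes P$. Then the Brauer quotient $C_\bP(R)$ has cohomology in at most one degree, and it is acyclic unless $R$ has a fixed point on $\bY_\bP$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) is \cite[Theorems~11.7 and~11.8]{BR03}. The isomorphism in (b) is that of \cite[Theorem~1.3]{BDR17}. It is composed of maps induced by morphisms between Deligne--Lusztig varieties attached to sequences of the groups $\bP$, $\bP'$ and their images under $F$. These morphisms involve no further choice, which gives the equivariance.

For (c) we apply \cite[\S\S3--4]{BDR17} to the disconnected group $\bH\rtimes P$. If $R$ has a fixed point, then it is conjugate to the diagonal of a $p$-subgroup $R_1$ of $\bL^F\rtimes P$. The fixed points of this diagonal form a Deligne--Lusztig variety of $C_\bH(R_1)$. Moreover $\br_{R_1}(e_s^{\bL})$ is a sum of idempotents of series which satisfy the hypothesis of (a) for $C^\circ_\bL(R_1)\leq C^\circ_\bH(R_1)$. So (c) follows from (a).
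\end{proof}

\section{Reduction to isolated blocks}

In this section $p$ is arbitrary, $b$ is a block of $G$, $S$ is a component of $G$, and $N$ is the product of the $t$ conjugates of $S$. We assume that $b$ covers a $G$-stable block of $N$, and we let $b_S$ be the block of $S$ under it. Up to and including Proposition~\ref{prop:jordan}, $S$ is a quotient of a group $\bG^F$ as in Theorem~\ref{thm:red}(b), and $b_S$ is not isolated.

\begin{lem}\label{lem:weil}
There is a connected reductive group $\wt\bN$ with connected centre, with a Steinberg endomorphism $F$, and with an action of $G$ by algebraic automorphisms commuting with $F$, such that:
\begin{enumerate}
\item[\rm(a)] $\bN:=[\wt\bN,\wt\bN]$ is obtained from $\bG^t$ by restriction of scalars;
\item[\rm(b)] $N$ is $G$-equivariantly isomorphic to $\bN^F/Z_0$ for a central subgroup $Z_0$, and $N$ acts on $\wt\bN$ by conjugation.
\end{enumerate}
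\end{lem}

\begin{proof}
Let $\wh\Sigma$ be the group of abstract automorphisms of $\bG$ generated by the bijective endomorphisms commuting with $F$. By \cite[\S2.5]{GLS98}, $\Sigma:=\wh\Sigma/\langle F\rangle$ is the automorphism group of both $\bG^F$ and $S/Z(S)$. Moreover $\wh\Sigma=\Sigma_0\rtimes\langle\sigma\rangle$, where $\Sigma_0$ is the subgroup of algebraic automorphisms and $\sigma$ is a Steinberg endomorphism. The group $\Sigma_0$ embeds in $\Sigma$. Put
$$\bG_1:=\{f:\Sigma\to\bG\mid f(ax)=a(f(x))\text{ for all }a\in\Sigma_0,\ x\in\Sigma\}$$
and $(F_1f)(x):=\sigma(f(\sigma^{-1}x))$. Then $\bG_1$ is a product of $m:=|\Sigma:\Sigma_0|$ copies of $\bG$. They are permuted cyclically by $F_1$, and $F_1^m$ acts on each of them as $F$. The group $\Sigma$ acts algebraically on $\bG_1$ by right translation, commuting with $F_1$. The map $f\mapsto f(1)$ is a $\Sigma$-equivariant isomorphism $\bG_1^{F_1}\to\bG^F$, and inner automorphisms of $\bG^F$ act on $\bG_1$ by conjugation.

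Let $\bN:=\bG_1^t$, with $G$ acting through $\Aut(N/Z(N))=\Sigma\wr\fS_t$. The surjection $\bN^F\to N$ is equivariant modulo $Z(N)$, hence equivariant because $\bN^F$ is perfect. Let $\bT_0$ be the quotient of a Borel subgroup of $\bN$ by its unipotent radical. Both $F$ and $G$ act canonically on $\bT_0$, and inner automorphisms act trivially. We take $\wt\bN:=(\bN\times\bT_0)/Z(\bN)$.
\end{proof}

Let $s\in\bN^{*F}$ be the series of the block of $N$ under $b$. Let $\bL$ be a Levi subgroup of $\bN$ dual to $\bL^*:=C_{\bN^*}(Z^\circ(C^\circ_{\bN^*}(s)))$, the smallest Levi subgroup containing $C^\circ_{\bN^*}(s)$. It meets each simple factor of $\bN$ in a proper subgroup. We put
$$L:=\bL^F/Z_0\qquad\text{and}\qquad H:=N_G(\bL,e_s^{\bL})\,.$$

\begin{lem}\label{lem:parabolic}
We have $G=NH$ and $\mu(H)<\mu(G)$. Every $p$-subgroup of $H$ stabilises a parabolic subgroup of $\bN$ with Levi complement $\bL$.
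\end{lem}

\begin{proof}
Every pair $(\bT,\theta)$ in the series $s$ of $\bN$ is $\bN^F$-conjugate to a pair in the series $s$ of $\bL$. Such a pair determines $\bL$, whose roots are those in the rational span of $\Phi_\theta$. Hence $e_s^{\bN}$ determines $(\bL,e_s^{\bL})$ up to $\bN^F$-conjugacy, and $G=NH$. By duality $(H\cap N)/L$ is a section of the abelian group $C_{\bN^*}(s)/C^\circ_{\bN^*}(s)$. Since $N$ is perfect and $Z(N)\leq L<N$, we get $H\cap N<N$ and $\mu(H)<\mu(G)$.

Let $P\leq H$ be a $p$-subgroup. It permutes the simple factors $\bG_i$ of $\bN$. It suffices to find for each $i$ a parabolic subgroup of $\bG_i$ with Levi complement $\bL_i:=\bL\cap\bG_i$ which is stable under the stabiliser $P_i$ of $\bG_i$. Let $s_i\in\bG_i^*$ be the component of $s$. Its geometric class in $\bL_i^*$ is $P_i$-stable.

Assume first that $P_i$ acts on $\bG_i$ by inner automorphisms. Then its image in $N_{\bG_i}(\bL_i)/\bL_i\cong N_{\bG_i^*}(\bL_i^*)/\bL_i^*$ lies in the image of $C_{\bG_i^*}(s_i)/C_{\bG_i^*}^\circ(s_i)$. The latter is a $p'$-group because $s_i$ is a $p'$-element. So $P_i$ acts through $\bL_i$, and any parabolic subgroup will do.

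Otherwise either $p=2$ and $\bG$ has type $A$, $D$ or $E_6$, or $p=3$ and $\bG$ has type $D_4$. Then the components of the proper Levi subgroup $\bL_i^*$ have type $A$, or possibly type $D$ if $p=2$. Thus $C^\circ_{\bG_i^*}(s_i)$ is a Levi subgroup of $\bL_i^*$, and so is equal to it. As $\bG_i^*$ is adjoint, $Z(\bL_i^*)$ is the torus $X(\bL_i)\otimes\overline{\IF}_r^\times$, and $s_i$ is a $P_i$-fixed element of this torus. Write $s_i=y\otimes\xi$ and put $v:=\sum_{a\in P_i}a(y)$. Then $v\otimes\xi=s_i^{|P_i|}$ has connected centraliser $\bL_i^*$. Hence $\langle v,\alpha^\vee\rangle=0$ only for the roots $\al\!\!\!\phantom{a}$%
$\alpha$ of $\bL_i$, and the parabolic subgroup defined by $\langle v,\alpha^\vee\rangle\geq0$ is $P_i$-stable.
\end{proof}

Fix a Sylow $p$-subgroup $P$ of $H$ and a $P$-stable parabolic subgroup $\bP$ with Levi complement $\bL$. Let $M$ be the $(kN,kL)$-bimodule of $Z_0$-coinvariants of $M_\bP$. The group $H_1:=LP$ acts on $\bY_\bP$, so $M$ is a module for $(N\times L)\Delta H_1$.

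\begin{lem}\label{lem:source}
The $k[(N\times L)\Delta H_1]$-module $M$ has endo-permutation sources.
\end{lem}

\begin{proof}
Put $\Gamma:=(\bN^F\times\bL^F)\rtimes P$. By Theorem~\ref{thm:BDR}(c), each Brauer quotient of the complex $C_\bP\otimes C_\bP^*$ of $p$-permutation $k\Gamma$-modules has cohomology only in degree~$0$. A map of $p$-permutation modules is split injective or split surjective as soon as all its Brauer quotients are injective or surjective, respectively \cite{Bou98}. So this complex is homotopy equivalent to its cohomology $M_\bP\otimes M_\bP^*$. The latter is therefore a $p$-permutation module, and the vertices of its summands have fixed points on $\bY_\bP$. Now $M_\bP$ is a summand of $M_\bP\otimes M_\bP^*\otimes M_\bP$. Hence it is a summand of a sum of modules $\Ind_R^\Gamma(M_\bP)$, where $R$ is a $p$-subgroup with a fixed point on $\bY_\bP$ and $M_\bP$ is an endo-permutation $kR$-module.

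The kernel $K$ of $\Gamma\to(N\times L)\Delta H_1$ acts on $\bY_\bP$ through the free action of $Z_0$. So $R\cap K$ acts trivially on $M_\bP$, and the $K$-coinvariants of $\Ind_R^\Gamma(M_\bP)$ are induced from the endo-permutation $k[RK/K]$-module $M_\bP$.
\end{proof}

\begin{prop}\label{prop:jordan}
The block $b$ is basic Morita equivalent to a block of a central $p'$-extension of a subgroup of $H$.
\end{prop}

\begin{proof}
Put $\wt N:=\wt\bN^F/Z_0$ and $\wt L:=(\bL Z(\wt\bN))^F/Z_0$, and let $e$ be the image of $e_s^{\bL}$ in $kL$. The group $\wt L$ acts on $M$ by conjugation. Let $U$ be the group of pairs $(h,u)\in H\times\GL(M)$ such that
$$u(xml)={}^hx\,u(m)\,{}^hl\qquad\text{and}\qquad u({}^{y}m)={}^{({}^hy)}u(m)$$
for all $x\in N$, $m\in M$, $l\in L$ and $y\in\wt L$. The action on $\bY_\bP$ defines a homomorphism $\tau:H_1\to U$. It sends $l\in L$ to $m\mapsto lml^{-1}$, and $\tau(L)\unlhd U$. For $h\in H$ let $u_h$ be the composite of the map $M_\bP\to M_{{}^h\bP}$ induced by $h$ and of $\psi:M_{{}^h\bP}\to M_\bP$. Theorem~\ref{thm:BDR}(b) shows that $u_h$ defines an element of $U$ above $h$, and that
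\begin{equation}\label{eq:stable}
u_h\,\tau(x)\,u_h^{-1}=\tau({}^hx)\qquad\text{whenever }x,{}^hx\in H_1\,.
\end{equation}
The group $U$ acts on $X:=kG\otimes_{kN}M$ by the $kG$-automorphisms $g\otimes m\mapsto gh^{-1}\otimes u(m)$. Write $\phi_h$ for the one given by $u_h$.

\smallskip\noindent\textsf{Step 1}: \emph{the endomorphism algebra of $X$.} Consider
$$\wt M:=k\wt N\otimes_{kN}M\cong M\otimes_{kL}k\wt L\,.$$
In $k\wt L$ the idempotent $e$ is the sum of the idempotents $e_{\wt s}$ of the $p'$-series $\wt s$ above $s$. Since $\wt\bN$ has connected centre, the centraliser of $\wt s$ is connected and lies in the dual Levi subgroup. This has two consequences (compare \cite[\S7]{BDR17}). First, each $\wt Me_{\wt s}$ induces a Morita equivalence, by Theorem~\ref{thm:BDR}(a). Second, $(H\cap N)/L$ permutes the $e_{\wt s}$ freely, and two of them define the same series of $\wt\bN$ if and only if they lie in the same orbit.

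For $n\in H\cap N$, the restriction of $\phi_n$ to $M$ extends to a $k\wt N$-automorphism of $\wt M$ which maps $\wt Me_{\wt s}$ onto $\wt M\,{}^ne_{\wt s}$. It follows that $\End_{k\wt N}(\wt M)$ is free over $k\wt Le$ with basis $\{\phi_n\mid n\in(H\cap N)/L\}$. The endomorphisms which preserve $M$ form $\End_{kN}(M)$, so this algebra is free over $kLe$ with the same basis. Consequently
\begin{equation}\label{eq:crossed}
\End_{kG}(X)\text{ is free over }kLe\text{ with basis }\{\phi_h\mid h\in H/L\}\,.
\end{equation}
The restriction of $\wt M$ to $N$ is a sum of copies of $M$. Hence $X$ is a progenerator for a sum of blocks of $kG$ which includes $kGb$.

An element of $U$ above $1$ extends to a bimodule automorphism of $\wt M$. It preserves each $\wt Me_{\wt s}$, so it is given by an element of $kLe$ which commutes with $\wt L$. Thus the kernel of $U\to H$ is the unit group of the commutative algebra $\cZ:=(kLe)^{\wt L}$.

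\smallskip\noindent\textsf{Step 2}: \emph{splitting off the radical.} Write $\cZ^\times=\cZ_0^\times\times J$, where $\cZ_0$ is spanned by the idempotents of $\cZ$ and $J:=1+\operatorname{rad}\cZ$. The group $J$ is abelian of $p$-power exponent, and $U/\tau(L)\cZ_0^\times$ is an extension of $H/L$ by $J$. Over the Sylow $p$-subgroup $H_1/L$ it is split by $\tau$. Hence it has a splitting $\tau'$. The difference between $\tau$ and $\tau'$ is a class in $H^1(H_1/L,J)$, and this class is stable by \eqref{eq:stable}. So it is restricted from $H/L$, and we may choose $\tau'$ to agree with $\tau$ on $H_1/L$. The preimage $U_0\leq U$ of $\tau'(H/L)$ is then an extension of $H$ by $\cZ_0^\times$ which contains $\tau(H_1)$.

\smallskip\noindent\textsf{Step 3}: \emph{conclusion.} Choose a primitive idempotent $c$ of $\cZ_0$ with $bXc\neq0$, and let $H_c$ be its stabiliser in $H$. The $kG$-modules $X\,{}^hc$ with $h\in H$ are all isomorphic, and the sum of the conjugates of $c$ is central in $\End_{kG}(X)$. So $bXc$ is a progenerator of $kGb$. Replacing $c$ by a conjugate, we may assume that $H_1\cap H_c$ has index prime to $p$ in $H_c$.

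The preimage of $H_c$ in $U_0$ acts on $Xc$ through a central extension of $H_c$ by $k^\times$. Choose in it a finite subgroup $\wh H$ which maps onto $H_c$ and contains the image of $\tau(H_1\cap H_c)$. By \eqref{eq:crossed}, the action of $\wh H$ identifies $\End_{kG}(Xc)$ with a direct factor of $k\wh H$. Therefore $bXc$ induces a Morita equivalence between $b$ and a block of $\wh H$.

Finally, the $k[G\times\wh H]$-module $Xc$ is induced from the module $Mc$ for the subgroup of pairs with the same image in $G/N$. This subgroup contains $(N\times L)\Delta(H_1\cap H_c)$ with index prime to $p$, and the latter acts on $Mc$ as in Lemma~\ref{lem:source}. So $Xc$ has endo-permutation sources.
\end{proof}

We need one more reduction, which is elementary.

\begin{prop}\label{prop:defectone}
Assume that $p\nmid|Z(S)|\cdot|\Out(S)|$, that $b_S$ has a defect group $P$ of order $p$, and that all simple $kSb_S$-modules are conjugate under $\Aut(S)$. Then $b$ is basic Morita equivalent to a block of a subgroup $H\leq G$ with $\mu(H)<\mu(G)$.
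\end{prop}

\begin{proof}
Let $c$ be the Brauer correspondent of $b_S$ in $L_0:=N_S(P)$, and let $\Sigma$ be the stabiliser of $(P,b_S)$ in $\Aut(S)$. The non-projective part $M_1$ of $b_SkSc$ induces a stable equivalence. The algebra $kL_0c$ is a symmetric Nakayama algebra whose projective indecomposable modules have length $p$. The Green correspondents of the simple $kSb_S$-modules are $\Sigma$-conjugate, so they have a common length $\ell$. As the two blocks have the same number of simple modules, they are all the indecomposable $kL_0c$-modules of length $\ell$. If $1<\ell<p-1$, then one of them maps onto the radical of one of them, and this map does not factor through a projective module. This contradicts Schur's lemma. So $\ell\in\{1,p-1\}$. By \cite[Theorem~2.1]{Lin96}, one of $M_1$ and $\Omega M_1$, call it $M_0$, induces a Morita equivalence.

Let $\Gamma$ be the group of permutations of $S$ generated by $\Sigma$, the left translations by $S$ and the right translations by $L_0$. The translations form a normal subgroup of index prime to $p$. Hence $M_1$ and $\Omega M_1$ extend to $\Gamma$, and $M_0$ is a summand of $\Ind_{\Delta P}^\Gamma V$ for an endo-permutation module $V$. The tensor power $M_0^{\otimes t}$ is then a summand of the $k[\Gamma\wr\fS_t]$-module induced from the $k[\Delta P\wr\fS_t]$-module $V^{\otimes t}$. So it has endo-permutation sources.

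Let $H$ be the normaliser in $G$ of the defect group $P^t$ of the block of $N$. Then $G=NH$ and $\mu(H)<\mu(G)$, and $H$ acts on $S^t$ through $\Sigma\wr\fS_t$. Thus $M_0^{\otimes t}$ is a module for $(N\times(N\cap H))\Delta H$, and Theorem~\ref{thm:clifford}(c) applies.
\end{proof}

\section{Isolated blocks of groups of Lie type}

The first two lemmas do not involve the prime $p$. For an irreducible character $E$ of a Weyl group, $a_E$ denotes Lusztig's $a$-invariant.

\begin{lem}\label{lem:cells}
Let $W'$ be a parabolic subgroup of a Weyl group $W$, let $E'\in\Irr(W')$, and let $E$ be a constituent of $\Ind_{W'}^WE'$. If $a_E=a_{E'}$ and $a_{E\otimes\sgn}=a_{E'\otimes\sgn}$, then $W'=W$.
\end{lem}

\begin{proof}
We use the standard properties of two-sided cells \cite[Chapter~5]{Lus84}, \cite[Chapter~14]{Lus03}. Let $\mathbf c$ be the cell of $W$ containing the cell of $E'$. The cell $\mathbf c(E_1)$ of any constituent $E_1$ of $\Ind_{W'}^WE'$ satisfies $\mathbf c(E_1)\leq\mathbf c$, with equality if and only if $a_{E_1}=a_{E'}$. Hence $\mathbf c(E_1)\leq\mathbf c(E)$, and likewise $\mathbf c(E_1\otimes\sgn)\leq\mathbf c(E\otimes\sgn)$. Tensoring with $\sgn$ reverses the order, so $\mathbf c(E_1)=\mathbf c(E)$.

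The sum $\rho$ of all reflections of $W$ acts on $E_1$ as the scalar $a_{E_1\otimes\sgn}-a_{E_1}$. It therefore acts as a scalar on $\Ind_{W'}^WE'$. Suppose that there is a reflection $w\notin W'$. Since $W'$ is the stabiliser of a vector, $w$ is the only reflection in $wW'$. So for $0\neq v\in E'$ the component of $\rho(1\otimes v)$ in $w\otimes E'$ is $w\otimes v\neq0$, a contradiction.
\end{proof}

Let $\bH$ be connected reductive, with $\nu_\bH$ positive roots. The degree polynomial $\Deg\chi$ of a character of $\bH^F$ is defined in \cite[\S2.3]{GM20}. It is linear in $\chi$ and depends only on the values of $\chi$ on unipotent elements. It is invariant under the bijective endomorphisms of $\bH$ which commute with $F$.

\begin{lem}\label{lem:degrees}
Let $\bM$ be an $F$-stable Levi subgroup of $\bH$ and let $\lambda\in\cE(\bM^F,s)$. If the degree polynomials of the irreducible constituents of $R_\bM^\bH\lambda$ are proportional to each other, then $C^\circ_{\bH^*}(s)\leq\bM^*$.
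\end{lem}

\begin{proof}
Let $W'\leq W$ be the Weyl groups of $C^\circ_{\bM^*}(s)\leq C^\circ_{\bH^*}(s)$, with respect to a common $F$-stable maximal torus. Then $W'$ is parabolic in $W$. For $\chi\in\cE(\bH^F,s)$ and $w\in W$ put $m_\chi(w):=\langle\chi,R_{\bT_w}^\bH(s)\rangle$. By \cite[4.23 and~4.26]{Lus84} and \cite{Lus88}, $m_\chi$ is a linear combination of functions $w\mapsto\operatorname{tr}(wF,E)$, for $F$-stable $E\in\Irr(W)$ such that $a_E$ is the valuation of $\Deg\chi$ and $\nu_\bH-a_{E\otimes\sgn}$ is its degree. The same holds for $m_\lambda$ on $W'$.

The projection $\pi$ onto uniform functions commutes with $R_\bM^\bH$, and $R_\bM^\bH\lambda$ does not vanish at $1$. So $\langle R_\bM^\bH\lambda,R_\bM^\bH\pi\lambda\rangle\neq0$, and some constituent $\chi$ of $R_\bM^\bH\lambda$ satisfies $\langle\chi,R_\bM^\bH\pi\lambda\rangle\neq0$. As $\pi\lambda$ is a multiple of $\sum_{w\in W'}m_\lambda(w)R_{\bT_w}^\bM(s)$, the functions $m_\lambda$ and $m_\chi$ are not orthogonal on $W'$. Hence there are $E'$ occurring in $m_\lambda$ and $E$ occurring in $m_\chi$ such that $E$ is a constituent of $\Ind_{W'}^WE'$.

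By assumption $\Deg\chi$ is proportional to $\Deg R_\bM^\bH\lambda$. The latter is the product of $\Deg\lambda$ and a polynomial of degree $\nu_\bH-\nu_\bM$ with non-zero constant term. Therefore $a_E=a_{E'}$ and $a_{E\otimes\sgn}=a_{E'\otimes\sgn}$, and Lemma~\ref{lem:cells} applies.
\end{proof}

For the rest of this section $p\geq5$, the group $\bG$ is simple and simply connected in characteristic $r\neq p$, the order of $Z(\bG)^F$ is prime to $p$, and $b$ is a non-principal isolated block of $\bG^F$, lying in the series $s$. The order of $s$ divides $4$, $5$ or $6$. It is $5$ only in type $E_8$, with $C^\circ_{\bG^*}(s)$ of type $A_4A_4$.

We recall some facts on a $p$-subgroup $R$ of a torus of $\bG$ (see \cite[\S13.2]{CE04}). The group $C_\bG(R)/C^\circ_\bG(R)$ is a $p$-group. If $R$ lies in a Levi subgroup $\bL$ for which $p$ is good, then $C_\bL(R)$ is connected and is a Levi subgroup. The prime $p$ is good for every Levi subgroup $\bL$, unless $\bL=\bG$ has type $E_8$ and $p=5$.

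If $(R,f)$ is a $b$-Brauer pair with $R$ in a torus, we say that $(\bT,\theta)$ \emph{belongs} to $(R,f)$ if it lies in the series of a block of $C^\circ_\bG(R)^F$ covered by $f$. We always take $\Phi_\theta$ inside the root system of $\bG$. By \cite[Theorem~3.2]{BM89} and \cite[\S4]{BDR17}, such a pair also belongs to every Brauer pair contained in $(R,f)$. Two pairs belonging to $(R,f)$ are geometrically conjugate under $C_\bG(R)$.

\begin{lem}\label{lem:toral}
Let $(R,f)$ be a $b$-Brauer pair with $R$ abelian.
\begin{enumerate}
\item[\rm(a)] The group $R$ lies in a torus, and $C_\bG(R)$ is connected unless $C^\circ_\bG(R)$ is a torus.
\item[\rm(b)] If $R$ is a defect group of $f$, then $\bM:=C^\circ_\bG(R)$ is a Levi subgroup, and $R$ is the Sylow $p$-subgroup of $Z^\circ(\bM)^F$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $R_1$ be a $p$-subgroup of a torus, and let $v\in C_\bG(R_1)\setminus C^\circ_\bG(R_1)$ be a $p$-element. By the facts above, $\langle R_1,v\rangle$ lies in no proper Levi subgroup, so it centralises no non-trivial torus. A semisimple automorphism of a connected reductive group which is not a torus fixes a non-trivial torus. Hence $\bT:=C^\circ_\bG(R_1)$ is a torus, and $v$ fixes no non-trivial $p'$-element of $\bT$. This proves the second assertion once the first is known.

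For the first, write $R=R_1\langle v\rangle$, where by induction $R_1$ lies in a torus. If $v\in C^\circ_\bG(R_1)$, we are done. Otherwise we are in the situation just described. Let $(R_1,f_1)\leq(R,f)$. Then $f_1$ is the sum of an orbit of blocks of $\bT^F$. Since $\br_{\langle v\rangle}(f_1)\neq0$, one of these is $v$-stable, and it must be the principal block. So $f_1$ is principal, and hence so is $b$, a contradiction.

(b) Suppose that $\bM$ is not a Levi subgroup. Then $C_\bG(Z^\circ(\bM))=\bG$ has type $E_8$ and $p=5$. So $\bM$ is semisimple with centre of order divisible by $5$, that is, $\bM$ has type $A_4A_4$ and $R=Z(\bM)$ has order $5$. As $F$ fixes $R$, each $F$-orbit of simple factors of $\bM$ gives a group $\SL_5^\varepsilon(q)$ with $5\mid q-\varepsilon$. The block $f$ contains a character of $\cE(\bM^F,s')$, where $s'$ has the same order as $s$. This order divides $4$ or $6$, so it divides $q^2-1$. Hence, for each such orbit, $s'$ is the image of an element of $\GL_5^\varepsilon(q)$ with centraliser $\prod_i\GL_{n_i}((\varepsilon q)^{d_i})$, where $d_i\leq2$ and so $\sum_i n_i\geq3$. By the hook formula every unipotent character of this centraliser has defect at least $a\sum_i n_i$, where $5^a=(q-\varepsilon)_5$. By Jordan decomposition every character in $\cE(\bM^F,s')$ has defect at least $2a$. This contradicts $|R|=5$.

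So $\bM$ is a Levi subgroup, and $Z(\bM)/Z^\circ(\bM)$ is a quotient of $Z(\bG)$. Its group of $F$-fixed points has order prime to $p$, so $R\leq Z^\circ(\bM)^F$. The Sylow $p$-subgroup of $Z^\circ(\bM)^F$ is normal in $C_\bG(R)^F$, so it lies in the defect group $R$.
\end{proof}

Blocks whose simple modules are all conjugate under automorphisms are studied in \cite{MNS18} and \cite{JZZ26}. We need the following local statement about them.

\begin{prop}\label{prop:orbit}
Let $(R,f_R)\leq(A,f_A)$ be $b$-Brauer pairs such that $A$ is an abelian defect group of $f_R$, and let $(\bT,\theta)$ belong to $(A,f_A)$. Assume that the simple modules in $f_R$ are all conjugate under $C_{\Aut(\bG^F)}(R)$. Then every root in $\Phi_\theta$ which is trivial on $R$ is trivial on $A$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:toral}, $\bM:=C^\circ_\bG(A)$ is a Levi subgroup, and we may assume that $\bH:=C_\bG(R)$ is connected. Let $\lambda$ be the canonical character of the block of $\bM^F$ under $f_A$ in whose series $(\bT,\theta)$ lies. The characters of this block are the $\lambda_\eta$ with $\eta\in\Irr(A)$. Here $\lambda_\eta(ay)=\eta(a)\lambda(y)$ for $a\in A$ and $y$ a $p'$-element, and $\lambda_\eta$ vanishes elsewhere. For $\eta\neq1$ the character $\lambda_\eta$ is non-trivial on a central $p$-subgroup. So $\lambda$ is the only one of them in the Lusztig series of a $p'$-element.

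Let $R\leq R_1\leq A$, put $\bH_1:=C^\circ_\bG(R_1)$, and let $(R_1,f_{R_1})\leq(A,f_A)$. We claim that all constituents of $R_\bM^{\bH_1}\lambda$ lie in a block covered by $f_{R_1}$. This is clear if $\bH_1=\bM$. Otherwise $C_\bG(R_1)$ is connected, and we argue by induction on $|A:R_1|$. Choose $1\neq\eta\in\Irr(A/R_1)$ and put $\gamma:=R_\bM^{\bH_1}(\lambda-\lambda_\eta)$. By the character formula for Lusztig induction, for a $p$-element $u$ the function $y\mapsto\gamma(uy)$ on the $p'$-elements of $C_{\bH_1}(u)^F$ is a linear combination of conjugates of the functions $R_\bM^{C^\circ_{\bH_1}(a)}\lambda$, with $a\in A\setminus R_1$ conjugate to $u$. By induction these belong to the Brauer pairs $(R_1\langle a\rangle,f_{R_1\langle a\rangle})$. Brauer's second main theorem shows that $\gamma$ lies in $f_{R_1}$. Since $R_\bM^{\bH_1}\lambda$ and $R_\bM^{\bH_1}\lambda_\eta$ lie in different Lusztig series, the claim follows.

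In particular all constituents of $R_\bM^\bH\lambda$ lie in $f_R$. The irreducible Brauer characters of $f_R$ are conjugate, so all characters of $f_R$ have proportional degree polynomials. By Lemma~\ref{lem:degrees}, every root of $\bH$ in $\Phi_\theta$ is a root of $\bM$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:red}}

We first compare the fusion in a block of $G$ with the fusion in a block of a component.

\begin{lem}\label{lem:omega}
Let $S$ be a component of $G$, let $R$ be a non-central $p$-subgroup of $S$, and let $f$ be a block of $C_S(R)$. There are a subgroup $Y$ of $\Out(S)$, induced by elements of $C_G(R)$ which stabilise $f$, and a canonical homomorphism
$$\omega:N_S(R,f)/C_S(R)\longrightarrow\Hom(Y,k^\times)$$
with the following properties.
\begin{enumerate}
\item[\rm(a)] The kernel of $\omega$ fixes every block of $C_G(R)$ which covers $f$.
\item[\rm(b)] Let $(R_0,f_0)\leq(R,f)$ be a Brauer pair of $S$ such that $R$ is an abelian defect group of $f_0$ and $R/R_0$ is cyclic. If $\omega$ is injective on $I:=N_{C_S(R_0)}(R,f)/C_S(R)$, then the simple modules in $f_0$ are all conjugate under $C_G(R)$.
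\end{enumerate}
\end{lem}

\begin{proof}
Put $K:=C_S(R)$ and let $C$ be the stabiliser of $f$ in $C_G(R)$. As $R$ is not central, $C_G(R)$ normalises $S$. So $K\unlhd C$, and $N_S(R,f)$ acts trivially on $C/K$. The algebra $(kCf)^K$ is graded by $C/K$, and its identity component is local. By \cite{Dad73}, the degrees whose components contain a unit form a subgroup $C_1/K$, and modulo a nilpotent graded ideal the algebra is a twisted group algebra of $C_1/K$. An element $x\in N_S(R,f)$ acts on this quotient by a linear character $\omega(x)$ of $C_1/K$. For $y\in C_G(S)$ the element $yf$ is a unit fixed by $x$. So $\omega(x)$ is a character of $Y:=C_1/KC_G(S)\leq\Out(S)$. The blocks of $C$ over $f$ are central idempotents of $(kCf)^K$, which gives (a).

In (b), $I$ is a $p'$-group acting faithfully on $R/R_0$, so it is cyclic. Let $J$ be its preimage. The unique simple $kKf$-module extends to $J$, and its extensions form one orbit under $\Hom(I,k^\times)$. If $y\in C_1$ and $u$ is a unit of degree $yK$, then conjugation by $u$ multiplies each $x\in J$ by an element of $Z(kKf)$ congruent to $\omega(x)(y)^{\pm1}$ modulo the radical. So $y$ twists the extensions by the character $x\mapsto\omega(x)(y)^{\pm1}$. If $\omega$ is injective on $I$, every character of $I$ arises in this way. Thus $C_1$ is transitive on the simple $kJf$-modules. The theory of cyclic blocks, applied to $C_S(R_0)/R_0$, gives an equivariant bijection between these and the simple modules in $f_0$ (see \cite{KS16}).
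\end{proof}

Now fix a basic Morita equivalence class of blocks. Choose in it a block $b$ of a group $G$ for which $\mu(G)$ is minimal and, subject to this, $|G:O_{p'}(Z(G))|$ is minimal. We keep this choice from now on.

\begin{proof}[Proof of Theorem~\ref{thm:red}(a) and (b)]
By Theorem~\ref{thm:clifford}(a), $b$ covers a unique block of each normal subgroup. Let $N$ be a normal subgroup containing $O_{p'}(Z(G))$ whose block is nilpotent. Theorem~\ref{thm:clifford}(b) and minimality give $N=O_p(N)\times O_{p'}(Z(G))$. Hence $O_{p'}(G)\leq Z(G)$. If the block of a component were nilpotent, the same would hold for the product of its conjugates and $O_{p'}(Z(G))$, which is impossible. Part (b) follows from Lemma~\ref{lem:parabolic} and Proposition~\ref{prop:jordan}.
\end{proof}

\begin{prop}\label{prop:centralise}
If $p\geq5$, then every hypercentral subgroup $Q$ of the fusion system $\cF$ of $b$ centralises $E(G)$.
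\end{prop}

\begin{proof}
Suppose that $Q_0:=C_Q(E(G))$ is a proper subgroup of $Q$. The $p$-group $\Aut_\cF(Q)$ fixes an element $z_1Q_0$ of order $p$ in $Q/Q_0$. Let $S$ be a component which $z_1$ does not centralise. The group $D_S:=D\cap S$ is a defect group of $b_S$, and it is not central because $b_S$ is not nilpotent. As $[z_1,D_S]\leq Q_0\cap E(G)\leq Z(E(G))$, the element $z_1$ normalises $S$. It induces on $S$ an automorphism of order $p$. We derive a contradiction in each of the following \smallskip cases.

\noindent\textsf{Case 1}: \emph{$b_S$ is principal.} Let $N$ be the product of the conjugates of $S$. Then $D$ is a Sylow $p$-subgroup of $ND$. For $R\leq D$ the block $e_R$ covers the principal block of $C_N(R)$, so it contains a module on which $C_N(R)$ acts trivially. As $N_N(R)$ acts trivially on $C_G(R)/C_N(R)$, it fixes $e_R$. By Alperin's fusion theorem the fusion system of $ND$ is contained in $\cF$. Hence every $ND$-conjugate of $z_1$ in $D$ lies in $z_1Q_0$. So the image of $z_1$ in $\overline G:=ND/C_{ND}(N)$ satisfies the hypothesis of Theorem~\ref{thm:Zstar}. This is absurd, since $O_{p'}(\overline G)=Z(\overline G)=1$.

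\smallskip
From now on $b_S$ is not principal. The group $S$ is either a quotient of a simply connected group $\bG^F$, or a covering group of an alternating group, of a sporadic group or of the Tits group, or an exceptional covering group of a group of Lie type. In all but the first case, $Z(S)$ and $\Out(S)$ are $\{2,3\}$-groups. In the first case $p\nmid|Z(\bG)^F|$. Indeed, otherwise $\bG^F=\SL_n^\varepsilon(q)$ with $p\mid q-\varepsilon$. Then the isolated block $b_S$ is unipotent, and hence principal \cite[Theorem~21.13]{CE04}. So $Z(S)$ is always a $p'$-group, and $z_1$ centralises $D_S$. When $S$ is a quotient of $\bG^F$ we identify Brauer pairs of $S$ with Brauer pairs of $\bG^F$.

Let $(D_S,f_{D_S})$ be a maximal $b_S$-Brauer pair with $f_{D_S}$ covered by $e_{D_S}$. For $R\leq D_S$ let $(R,f_R)\leq(D_S,f_{D_S})$. Then $e_R$ covers $f_R$. This follows by descending induction, since $\br_{R'}(e_Rf_R)e_{R'}f_{R'}=e_{R'}f_{R'}$ for $R\unlhd R'\leq D_S$.

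If $S$ is of Lie type in characteristic $p$, then $D_S$ is a Sylow $p$-subgroup \cite{Hum71}, and its centraliser in $\Aut(S)$ is $Z(D_S)$ \cite[Corollary~3.1.4]{GLS98}. So if $z_1$ is outer on $S$, we are in the next \smallskip case.

\noindent\textsf{Case 2}: \emph{$S$ is a quotient of $\bG^F$ in characteristic $r\neq p$, and $z_1$ is outer on $S$.} As $p\geq5$ and $p\nmid|Z(\bG)^F|$, a generator of $\langle z_1\rangle$ acts as a Steinberg endomorphism $F_0$ with $F_0^p=F$ \cite[Proposition~4.9.1]{GLS98}. Let $A$ be a maximal abelian normal subgroup of $D_S$. It is a defect group of $f_A$. By Lemma~\ref{lem:toral}(b) it is the Sylow $p$-subgroup of $\bT^F$, for the $F_0$-stable torus $\bT:=Z^\circ(C^\circ_\bG(A))$. Since $z_1$ centralises $A$, we have $1\neq A\leq\bT^{F_0}$. Taking determinants on the cocharacter lattice of $\bT$, we find
$$\pm|\bT^F:\bT^{F_0}|=\det(1+F_0+\cdots+F_0^{p-1})\equiv\det(F_0-1)^{p-1}\equiv0\pmod p\,,$$
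a contradiction.

\smallskip
So $z_1$ acts on $S$ as an element $z\in Z(D_S)$ of order $p$. Let $z\in R\leq D_S$, and let $x\in N_S(R)$ fix $e_R$. As $Q$ is normal in $\cF$, some element of $xC_G(R)$ induces an $\cF$-automorphism of $Q$, and so fixes $z_1Q_0$. Therefore
\begin{equation}\label{eq:fix}
\text{every }x\in N_S(R)\text{ which fixes }e_R\text{ centralises }z\,.
\end{equation}
The pair $(D_S,f_{D_S})$ is a maximal Brauer pair of the block $f_{\langle z\rangle}$ of $C_S(z)$. After conjugating in $C_S(z)$, we deduce from \eqref{eq:fix} and Lemma~\ref{lem:omega}(a) that
\begin{equation}\label{eq:Z}
\begin{gathered}
\text{for every Brauer pair }(R,f)\geq(\langle z\rangle,f_{\langle z\rangle})\text{ of }S\text{ with }z\in Z(R),\\
\text{the kernel of }\omega\text{ centralises }z\,.
\end{gathered}
\end{equation}
This kernel contains all $p$-elements and all commutators of \smallskip $N_S(R,f)/C_S(R)$.

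\noindent\textsf{Case 3}: \emph{$S$ is a quotient of $\bG^F$ in characteristic $r\neq p$.} Let $(\bT,\theta)$ belong to $(\langle z\rangle,f_{\langle z\rangle})$. As $b_S$ is isolated, $\Phi_\theta$ has full rank. The index of its span in the root lattice has no prime divisor larger than $3$, except in type $A_4A_4\subset E_8$, where it is $5$ and $p\neq5$. So this index is prime to $p$. Since $z$ is not central, some root in $\Phi_\theta$ is non-trivial on $z$.

Consider all choices of a Brauer pair $(R,f)\geq(\langle z\rangle,f_{\langle z\rangle})$ with $R$ abelian, a pair $(\bT,\theta)$ belonging to it, and a root $\alpha\in\Phi_\theta$ with $\alpha(z)\neq1$. Make a choice for which $R_0:=R\cap\ker\alpha$ has maximal order. Let $(R_0,f_0)\leq(R_0\langle z\rangle,f_1)\leq(R,f)$, and let $(A,f_A)$ be a maximal Brauer pair of the block $f_1$.

Let $u\in A$. The group $R':=R_0\langle z,u\rangle$ is abelian. Let $(\bT',\theta')$ belong to the Brauer pair of $R'$ in $(A,f_A)$. It is geometrically conjugate to $(\bT,\theta)$ under $C_\bG(R_0\langle z\rangle)$. So some $\alpha'\in\Phi_{\theta'}$ is trivial on $R_0$ and non-trivial on $z$. By maximality $\alpha'$ is injective on $R'/R_0$, which is therefore cyclic. Thus $\langle zR_0\rangle$ is the only subgroup of order $p$ of $A/R_0$. As $p$ is odd, $A/R_0$ is cyclic and $A$ is abelian.

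By \eqref{eq:Z}, the $p$-elements of $I:=N_{C_S(R_0)}(A,f_A)/C_S(A)$ centralise $z$. They are trivial, because $(A,f_A)$ is maximal for $f_1$. So $I$ is a $p'$-group, and $A$ is a defect group of $f_0$. Every non-trivial element of $I$ acts without fixed points on $A/R_0$, so it moves $z$. By \eqref{eq:Z}, $\omega$ is injective on $I$. By Lemma~\ref{lem:omega}(b), the simple modules in $f_0$ are all conjugate under $C_G(A)$. Now take a pair belonging to $(A,f_A)$. As above, it has a root which is trivial on $R_0$ and non-trivial on $z$. This contradicts \smallskip Proposition~\ref{prop:orbit}.

\noindent\textsf{Case 4}: \emph{$S$ is a quotient of $\bG^F$ in characteristic $p$.} For $R=D_S$ we have $Y=1$, and $N_S(R)$ fixes every block of $C_S(R)=Z(R)\times Z(S)$. The group $Z(R)$ lies in the root subgroup of the highest root $\alpha$, on which $\alpha^\vee(2)$ acts as multiplication by $4\neq1$. This contradicts \eqref{eq:Z}.

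\smallskip
In the remaining cases $Z(S)$ and $\Out(S)$ are \smallskip $\{2,3\}$-groups.

\noindent\textsf{Case 5}: \emph{$|D_S|=p$.} By \eqref{eq:Z}, $\omega$ is injective for $R=D_S$. By Lemma~\ref{lem:omega}(b) with $R_0=1$, the simple modules in $b_S$ are all conjugate. Then Proposition~\ref{prop:defectone} contradicts the minimality of \smallskip $\mu(G)$.

\noindent\textsf{Case 6}: \emph{$S/Z(S)=\fA_n$ and $|D_S|>p$.} Then $D_S$ maps onto a Sylow $p$-subgroup of $\fA_{pw}$ for some $w\geq2$ (see \cite{Cab88} for the faithful blocks). Its centre lies in the subgroup $R\cong\IF_p^w$ generated by $w$ disjoint $p$-cycles. Let $K$ and $J$ be the preimages in $S$ of $\fA_{pw}$ and $\fA_{n-pw}$. They commute because $\fA_{pw}$ is perfect, and $C_S(R)=R\times J$. So $N_K(R)$ fixes $f_R$. For $a\in\IF_p^\times$, the diagonal matrix with entries $a^2$ and $a^{-2}$ in any two places and $1$ elsewhere is induced by a commutator in $N_K(R)$. Since $p\geq5$, these matrices have no common non-trivial fixed point on $R$. This contradicts \eqref{eq:Z}.

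\smallskip
There remain the covering groups of the sporadic groups and of the Tits group, and the exceptional covering groups, with $|D_S|\geq p^2$. The structure of the normalisers used below is taken from \cite{ATLAS} and \cite[Tables~5.3]{GLS98}. We put \smallskip $\overline S:=S/Z(S)$.

\noindent\textsf{Case 7}: \emph{$|S|_p=p^2$.} Here $D_S\cong C_p\times C_p$, and $W:=N_S(D_S)/C_S(D_S)$ is one of the following non-abelian $p'$-subgroups of $\GL_2(p)$.
$$\begin{array}{c|l|l}
p&\overline S&W\\\hline
5&J_2,\ G_2(4)&D_{12}\\
5&Suz&4\times\fS_3\\
5&O_8^+(2)&4\circ D_8\\
5&He,\ {}^2F_4(2)'&4\fA_4\\
5&Fi_{22},\ Fi_{23},\ Fi_{24}',\ F_4(2),\ {}^2E_6(2)&4\fS_4\\
7&Co_1,\ F_4(2),\ {}^2E_6(2)&3\times2\fA_4\\
7&Th,\ B&3\times2\fS_4\\
11&M&5\times2\fA_5
\end{array}$$
The group $C_S(D_S)/D_SZ(S)$ is trivial, except that it is $C_2$, $\fA_4$ and $C_3$ for $Fi_{23}$, $Fi_{24}'$ and ${}^2E_6(2)$ with $p=5$, and $C_2\times C_2$ for $B$ with $p=7$. In these four cases at most four blocks of $C_S(D_S)$ lie over a given character of $Z(S)$, and $W$ has no abelian subgroup of index at most $4$. So the stabiliser of $f_{D_S}$ in $W$ is always non-abelian. Its derived subgroup is a non-trivial $p'$-subgroup of $\SL_2(p)$, and so it does not fix $z$. This contradicts \smallskip \eqref{eq:Z}.

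\noindent\textsf{Case 8}: \emph{$|S|_p\geq p^3$.} The group $\overline S$ is one of $HS$, $McL$, $HN$, $Ru$, $Co_3$, $Co_2$, $Co_1$, $Th$, $Ly$, $B$, $M$ for $p=5$, one of $He$, $O'N$, $Fi_{24}'$, $M$ for $p=7$, $J_4$ for $p=11$, or $M$ for $p=13$. In particular $|\Out(S)|\leq2$. Put $C:=C_S(z)$, $f:=f_{\langle z\rangle}$ and $W:=N_S(\langle z\rangle)/C$. For $p\geq7$ the group $W$ is not a $2$-group. For $p=5$ it has order $4$, except for the classes $5C$ and $5D$ of $HN$, where it has order $2$.

We claim that $f$ is fixed by all squares in $W$, and by all of $W$ if $p=5$ and $\Out(S)\neq1$. If $F^*(C)=O_p(C)\times Z(S)$, then $C$ has only one block over each character of $Z(S)$, and the claim is clear. Otherwise $C=\langle z\rangle\times K$, the block $f$ corresponds to a block of $K$ of positive defect, and $\overline K:=K/Z(S)$ is as follows.
\begin{itemize}
\item $p=5$ and $\overline K$ is $\fA_5$ (in $HS$, $Ru$, $Co_3$) or $U_3(5)$ (in $HN$). These are groups of Lie type in characteristic $5$, so $f$ is determined by its central character.
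\item $\overline K$ is $J_2$ or $HN$ (in $Co_1$, $M$, with $p=5$), or $L_3(2)$, $\fA_7$ or $He$ (in $He$, $Fi_{24}'$, $M$, with $p=7$), or $L_3(3)$ (in $M$, with $p=13$). Here $|\Out(\overline K)|=2$, so squares act on $K$ as inner automorphisms.
\item $p=5$ and $\overline K$ is $\fS_5$ or $HS{:}2$ (in $Co_2$, $B$). Here $N_{\overline S}(\langle z\rangle)=5{:}4\times\overline K$ and $|Z(S)|\leq2$, so the square of an element of order $4$ of the first factor centralises $K$.
\item $p=5$ and $\overline K=(\fA_5\times\fA_5).2$ (in $Co_1$). An element inverting $z$ centralises $\overline K$, which settles the blocks trivial on $Z(S)$. In $2.Co_1$ the group $K$ contains $\SL_2(5)\circ\SL_2(5)$ with index $2$, so it has at most two faithful blocks.
\end{itemize}
This proves the claim. If $p\geq7$, then a non-trivial element of $W$ of odd order fixes $f$ and lies in the kernel of $\omega$. If $p=5$ and $|W|=4$, then the involution of $W$ fixes $f$. It lies in the kernel of $\omega$, because either $Y=1$ or it is the square of an element fixing $f$. Finally, the classes $5C$ and $5D$ of $HN$ are interchanged by the outer automorphisms, so for them $Y=1$, and $W$ fixes $f$. Each of these contradicts \eqref{eq:Z}.
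\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}(c)]
Let $Q$ be hypercentral, and put $P:=O_p(G)$. By part (a), $F^*(G)=PZ(G)E(G)$ and $e_P$ is $G$-stable. So every element of $G$ induces an $\cF$-automorphism of $P$. As $Q$ is normal in $\cF$, it follows that $G=N_G(Q)C_G(P)$. By Proposition~\ref{prop:centralise},
$$[Q,C_G(P)]\leq C_G(E(G))\cap C_G(P)=C_G(F^*(G))\leq PZ(G)\,.$$
Hence the nilpotent group $QPZ(G)$ is normal in $G$, and $Q\leq P$. So $C_G(P)$ centralises $Q$, and $Q\unlhd G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
By Theorem~\ref{thm:basic}(a) and (b), we may replace $b$ by the block given by Theorem~\ref{thm:red}. Then $Q\unlhd G$, and $e_Q$ is the unique block of $C_G(Q)$ covered by $b$. Hence $G=N_G(Q,e_Q)=DC_G(Q)$ and $b=e_Q$. This proves (b). Part (a) is a special case, since then $D\leq C_G(Q)$. The corollary follows from Theorem~\ref{thm:basic}(c), as a Morita equivalence over $\cO$ preserves decomposition numbers, heights and centres.
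\end{proof}

\begin{rem}\label{rem:small}
The hypothesis $p\geq5$ is used only for Proposition~\ref{prop:centralise}, and Case~1 of its proof holds for every prime. For $p\in\{2,3\}$ it therefore remains to treat components with a non-principal block, which is isolated if the component is of Lie type in non-defining characteristic. Our arguments do not cover them. Lemma~\ref{lem:toral} fails for these primes, graph automorphisms of order $p$ appear, and the list of blocks of sporadic groups and exceptional covering groups to be examined is much longer.
\end{rem}

\end{document}
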